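# The two-user interference channel has no single-letter capacity formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for certain fixed finite alphabets, the capacity region of the two-user discrete memoryless interference channel is not given by any single-letter or finite-letter formula with bounded auxiliary alphabets. The same holds for the interference channel with a cognitive relay, even in its strong interference regime. We compute, to first order, the sum capacity of a two-parameter family of channels. The result has infinitely many corners, which no such formula can produce. We also show that no algorithm approximates the slope of the sum capacity along a segment joining two deterministic channels.

## 1. Introduction

A two-user interference channel is a memoryless channel $W(y_1,y_2|x_1,x_2)$ on finite alphabets. The two senders have independent messages, and receiver $k$ must decode message $k$. We write $C(W)$ for the sum capacity under vanishing average error. Logarithms are natural.

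The interference channel with a cognitive relay (IFC-CR) has a third input $X_c$, which may depend on both messages. For both models, the central open problem is to find a single-letter formula for the capacity region.

### Previous results

Ahlswede [4] gave a limiting expression for the interference channel. For the sum rate it reads

$$C(W)=\sup_{n}\ \sup_{X_1^n\perp X_2^n}\ \frac1n\big[I(X_1^n;Y_1^n)+I(X_2^n;Y_2^n)\big].\tag{1}$$

Single-letter formulas are known for special classes, such as strong interference at both receivers [6]. For the IFC-CR, Rini, Tuninetti, Devroye and Goldsmith [1] proved an outer bound under the *strong interference* condition

$$I(Y_2;X_2,X_c|X_1)\le I(Y_1;X_2,X_c|X_1)\quad\text{for all }P_{X_1}P_{X_2}P_{X_c|X_1X_2}.\tag{2}$$

They showed that it is tight under a further "very strong interference" condition. See [2, 3] for later special cases.

Particular candidates for a general formula have been refuted. Nair, Xia and Yazdanpanah [7] showed that the Han–Kobayashi region [5] is improved by its two-letter extension. Huang, Liu and Liu [8] recently did the same for Marton's broadcast region. Such results leave open that another formula works, perhaps with more letters or more auxiliary variables.

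The question whether single-letter characterizations always exist is discussed by Körner [9]. Impossibility results are known for channels with memory [10], and undecidability results for networks and entropy constraints whose size grows with the instance [11, 12]. In the other direction, Li [13] described general capacity regions by formulas that quantify over random variables with unbounded alphabets. To my knowledge, no earlier result excludes a formula with bounded alphabets for the memoryless two-user interference channel.

### New results

Fix the channel alphabets, so that $W$ is a point of a Euclidean space. A **finite-letter formula** is a condition on $W$ and the rates that is built in finitely many steps from:

- polynomial equations and inequalities, with real coefficients, in real variables, entries of $W$, and entropies of distributions on fixed finite sets whose probabilities are polynomials in those variables and entries;
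- the connectives "and", "or" and "not";
- the quantifiers $\exists$ and $\forall$ over real variables, and hence over distributions and auxiliary channels on fixed finite alphabets.

The formula may depend arbitrarily on the channel alphabets. The definition covers all single-letter regions with cardinality bounds and their $k$-letter extensions for fixed $k$. It allows Markov and algebraic constraints on the auxiliaries, max–min expressions, closures and convex hulls.

**Theorem 1.** *There are finite alphabets for which neither the capacity region nor the sum capacity of the two-user interference channel is given by a finite-letter formula. This holds even if the formula need only be correct when receiver 1 observes $X_2$ without noise. The same conclusion holds for the IFC-CR, even within the strong interference regime (2).*

Thus every finite-letter inner bound and every finite-letter outer bound is loose for some channel on these alphabets. In particular, the capacity theorem of [1] cannot be extended from very strong to strong interference by any such formula.

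Theorem 1 follows from a capacity calculation. Let $\varphi:[0,\infty)\to[0,1)$ satisfy $\varphi(j)=j/(j+1)$ at the integers and be affine between consecutive integers.

**Theorem 2.** *There are a prime $p$ and channels $W_{\varepsilon,t}$ on fixed alphabets, with $|\mathcal X_1|=2p^{28}$ and $|\mathcal X_2|=12p^{14}$, such that for every $t\ge0$, as $\varepsilon\downarrow0$,*

$$C(W_{\varepsilon,t})=\log(2p^{21})+\varepsilon\Big(\log12-\frac{\varphi(t)}{1152}\Big)+O_t(\varepsilon^2).$$

*In these channels receiver 1 observes $X_2$. The transition probabilities are built from $\varepsilon$ and $t$ by arithmetic and the inverse binary entropy function.*

The same construction gives an algorithmic obstruction.

**Theorem 3.** *No algorithm, given two deterministic interference channels $W_0,W_1$ on common alphabets and a rational $\tau>0$, approximates*

$$\limsup_{\varepsilon\downarrow0}\frac{C((1-\varepsilon)W_0+\varepsilon W_1)-C(W_0)}{\varepsilon}$$

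*to within $\tau$, even under the promise that this number is finite.*

These theorems do not say that the capacity of an individual channel cannot be approximated. They also do not address Gaussian channels or broadcast channels.

### Results used

Besides (1), we use three known theorems. For random variables in a finite abelian group, the entropic Ruzsa distance is

$$d[X;Y]=H(X'-Y')-\tfrac12H(X)-\tfrac12H(Y),$$

where $X',Y'$ are independent copies of $X,Y$. It is nonnegative and symmetric and satisfies the triangle inequality [17]. Write $U_V$ for a uniform element of $V$.

**Polynomial Freiman–Ruzsa theorem** (Gowers, Green, Manners and Tao [14, Theorem 1.3]). *For every random variable $X$ in $\mathbb F_p^N$ there is a subspace $V$ with $d[X;U_V]\le K_p\,d[X;X]$, where $K_p$ depends only on $p$.*

**O-minimality** (Wilkie [15]). *Every subset of $\mathbb R$ that is first-order definable, with real parameters, in $\mathbb R_{\exp}=(\mathbb R,+,\cdot,<,\exp)$ is a finite union of points and intervals.*

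**Inseparability of tilings** (Gurevich and Koryakov [16]). *No always-halting algorithm accepts every finite set of Wang tiles that has a doubly periodic tiling of $\mathbb Z^2$ and rejects every set that has no tiling.*

### Idea of the proof

In our channels, sender 2 has a "selector" input that determines which linear function of sender 1's signal interferes at receiver 2. Varying the selector earns a small extra rate, of order $\varepsilon$. Sender 2 can collect all of this extra rate only if sender 1's code performs well for every selector value. We show that such a code must contain an approximate matrix solution of a prescribed system of polynomial equations. The size of the matrices corresponds to the blocklength, so one fixed alphabet detects solutions of every size.

## 2. A channel for each system of matrix equations

Let $\mathcal Q$ be a nonempty finite set of polynomials of degree at most two, with integer coefficients, in noncommuting variables $x_1,\dots,x_v$, where $v\ge1$. Fix weights $\theta_1,\dots,\theta_v\ge0$. Put

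$$m=3+v+|\mathcal Q|\ge5,\qquad r=v+1,\qquad \kappa=\frac1{8m^2}.$$

### 2.1 The field

Define the cross-ratio

$$\chi(a,b,c,d)=\frac{(d-a)(b-c)}{(b-d)(c-a)}.$$

**Lemma 4.** *From $m\ge5$ one can compute a prime $p$ and distinct $\lambda_1,\dots,\lambda_m\in\mathbb F_p$ such that the identity is the only permutation $\pi$ of $[m]$ satisfying*

$$\chi(\lambda_{\pi(1)},\lambda_{\pi(2)},\lambda_{\pi(3)},\lambda_{\pi(j)})=\chi(\lambda_1,\lambda_2,\lambda_3,\lambda_j)\quad\text{for all }j\ge4.$$

*Proof.* First regard the $\lambda_a$ as indeterminates over $\mathbb Q$. Since $\chi$ depends on all four arguments, the identities force $\pi$ to preserve each set $\{1,2,3,j\}$. As $m\ge5$, $\pi$ fixes every $j\ge4$. Comparing the zero and the pole in the variable $\lambda_4$ gives $\pi(1)=1$ and $\pi(2)=2$, so $\pi$ is the identity.

Each other permutation therefore yields a nonzero integer polynomial, namely the numerator of a failed identity. Multiply these polynomials together and by $\prod_{a<b}(\lambda_a-\lambda_b)$. Choose integers at which the product is nonzero, and a prime not dividing its value. ∎

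Fix these choices, and write $\mathbb F=\mathbb F_p$ and $\ell=r\log p$. For a tuple $\mathbf x=(x_1,\dots,x_v)$ of $k\times k$ matrices over $\mathbb F$, put

$$\operatorname{err}(\mathbf x)=\sum_{q\in\mathcal Q}\operatorname{rank}q(\mathbf x).$$

Call $\mathbf x$ a *solution* if $\operatorname{err}(\mathbf x)=0$. By subadditivity of rank, any fixed polynomial $f$ in the two-sided ideal generated by $\mathcal Q$ satisfies

$$\operatorname{rank}f(\mathbf x)\le K_f\operatorname{err}(\mathbf x),\tag{3}$$

with $K_f$ independent of $k$ and $\mathbf x$.

### 2.2 The channel

Let $E=\mathbb F^r\times\mathbb F^r$, with elements $(\alpha,\beta)=(\alpha_0,\dots,\alpha_v,\beta_0,\dots,\beta_v)$. Define $L:E\to\mathbb F^r$ by

$$L(\alpha,\beta)=(\alpha_0,\beta_1,\dots,\beta_v).$$

For a matrix $Q=(Q_{\mu\nu})_{0\le\mu,\nu\le v}$ over $\mathbb F$, let $T_Q(\alpha,\beta)=(0,Q\alpha)$. Any product of two such maps is zero. Hence the maps $\lambda+T_Q$, with $\lambda\in\mathbb F$, form a commutative ring. Taking the *scalar part* $\lambda$ is a ring homomorphism, and an element is invertible exactly when its scalar part is nonzero.

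Set $x_0=1$. Let $T_1=T_2=T_3=0$, and let $T_4,\dots,T_m$ be the maps $T_Q$ for the following matrices:

1. for each $q\in\mathcal Q$, one matrix with $q=\sum_{\mu,\nu}Q_{\mu\nu}x_\mu x_\nu$ modulo $p$;
2. for each $\mu\in[v]$, the matrix with $Q_{\mu0}=1$, $Q_{0\mu}=-1$ and all other entries zero.

Put $N_a=\lambda_a+T_a$. These maps commute, and $N_a-N_b$ is invertible for $a\ne b$. Define a cost on $E$ by

$$c(\alpha,\beta)=\frac p{p-1}\sum_{\nu=1}^v\theta_\nu\,\mathbf 1[\alpha_\nu\ne0].$$

For $0\le\varepsilon\le1$ with $\varepsilon\max c\le\log2$, the channel $W_\varepsilon$ has inputs

$$X_1=(A,B,D_1)\in E\times E\times\{0,1\},\qquad X_2=(S,D_2)\in[m]\times E.$$

With $F=A+N_SB$, its outputs are

$$Y_1=(X_2,\ LF,\ LB,\ D_1\oplus Z),\qquad Y_2=(D_2+F,\ \tilde S).$$

Here $\tilde S$ equals $S$ with probability $\varepsilon$ and is an erasure otherwise, the erasure event being independent of everything else. Given the inputs, $Z$ is a Bernoulli variable with parameter in $[0,\frac12]$ and entropy $\varepsilon c(B)$. Put $C_0=3\ell+\log2$.

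**Theorem 5.**

(a) *Suppose $\mathcal Q$ has a solution of size $k\ge1$ in which $x_\nu$ has $k_\nu$ nonzero rows. Then*

$$C(W_\varepsilon)\ge C_0+\varepsilon\Big(\log m-\frac1k\sum_\nu\theta_\nu k_\nu\Big)-O(\varepsilon^2).$$

(b) *Suppose there are $\gamma\in[0,\kappa]$ and $K_0\ge0$ such that all matrix tuples of every size $k$ satisfy*

$$\sum_\nu\theta_\nu\operatorname{rank}x_\nu+K_0\operatorname{err}(\mathbf x)\ge\gamma k.\tag{4}$$

*Then*

$$C(W_\varepsilon)\le C_0+\varepsilon(\log m-\gamma)+O(\varepsilon^2).$$

### 2.3 The sum capacity

Let $\Omega$ be a finite set of coordinates, and let $(A,B)$ be any random element of $E^\Omega\times E^\Omega$. Maps on $E$ act coordinatewise, and $B_J$ denotes the restriction of $B$ to $J\subseteq\Omega$.

For a *pattern* $s\in[m]^\Omega$, let $F^s=(A_i+N_{s_i}B_i)_{i\in\Omega}$. Define its *deficit* by

$$\begin{aligned}\delta(s)&=\ell|\Omega|+H(F^s)-H(LF^s,LB)\\&=H(F^s|LF^s)+\big[\ell|\Omega|-H(LB|LF^s)\big].\end{aligned}\tag{5}$$

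Both terms in the last line are nonnegative. Since each coordinate of $LB$ has entropy at most $\ell$, it follows that

$$H(F^s|LF^s)\le\delta(s),\qquad H(LB_J|F^s)\ge\ell|J|-\delta(s)\quad(J\subseteq\Omega).\tag{6}$$

Now take independent input blocks of length $n$, and omit the superscript $n$. Since $Y_1$ contains $X_2$,

$$I(X_1;Y_1)=I(X_1;Y_1|X_2)\le H(LF,LB|S)+n\log2-\varepsilon\sum_i\mathbb Ec(B_i).$$

Since $H(Y_2|X_2)=H(F|S)+H(\tilde S|S)$ and $\log|E|=2\ell$,

$$I(X_2;Y_2)\le2\ell n+I(S;\tilde S)-H(F|S).$$

Both bounds are equalities when the blocks $D_1,D_2$ are uniform and independent of everything else. So (1) gives

$$C(W_\varepsilon)=C_0+\sup_n\ \sup_{S\perp(A,B)}\frac1n\Big[I(S;\tilde S)-\mathbb E\delta(S)-\varepsilon\sum_{i=1}^n\mathbb Ec(B_i)\Big].\tag{7}$$

In particular $C(W_0)=C_0$. Indeed, the deficit vanishes when $S=1$ and $A,B$ are independent and uniform on a complement of $\ker L$.

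### 2.4 Proof of Theorem 5(a)

Write elements of $E^k$ as $(\alpha,\beta)$ with all $\alpha_\nu,\beta_\mu\in\mathbb F^k$. Let

$$V=\Big\{(\alpha,\beta):\ \alpha_\nu=x_\nu\alpha_0\text{ for all }\nu,\quad\sum_{\mu=0}^vx_\mu\beta_\mu=0\Big\}.$$

The map $L$ is a bijection from $V$ to $(\mathbb F^r)^k$. Each listed matrix $Q$ satisfies $\sum Q_{\mu\nu}x_\mu x_\nu=0$, so $T_QV\subseteq V$. Hence every $N_a$ preserves $V$.

Let $A,B$ be independent and uniform on $V$. Let $S=(a,\dots,a)$ with $a$ uniform on $[m]$. For each $a$, the vectors $A+N_aB$ and $B$ are independent and uniform on $V$, so the deficit is zero. Also

$$I(S;\tilde S)=(1-(1-\varepsilon)^k)\log m.$$

An entry of $x_\nu\alpha_0$ is uniform if the corresponding row of $x_\nu$ is nonzero, and is zero otherwise. Therefore $\sum_i\mathbb Ec(B_i)=\sum_\nu\theta_\nu k_\nu$. Substituting in (7) proves the claim. ∎

## 3. The converse

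Assume (4) throughout this section. Constants may depend on the construction and on $K_0$, but never on $\Omega$, the patterns, or the law of $(A,B)$.

**Proposition 6.** *Let $s^1,\dots,s^m\in[m]^\Omega$ be patterns, each of deficit at most $\delta$. Let*

$$\mathcal I=\{i\in\Omega:s^j_i=j\text{ for all }j\in[m]\}.$$

*Then*

$$\sum_{i\in\mathcal I}\big(\gamma-\mathbb Ec(B_i)\big)\le O\big(\delta+\sqrt{|\Omega|\delta}\big).\tag{8}$$

The left side of (8) is linear in the law of $B$, and the right side is concave in $\delta$. We may therefore condition on a random variable and prove (8) for each conditional law with its own error parameter, provided the mean of that parameter is $O(\delta)$. We do so in Steps 1 and 2. We may also assume $\mathcal I\ne\emptyset$.

### Step 1. Removing coordinates where two patterns agree

Suppose $s,s'$ have deficit at most $\delta$ and differ exactly on $G\subseteq\Omega$. Write $F=F^s$ and $F'=F^{s'}$. The pairs $(F,F')$ and $(F,B_G)$ determine each other, and $F=F'$ outside $G$. Thus (6) gives

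$$\ell|G|-\delta\ \le\ H(B_G|F)=H(F'|F)\ \le\ H(LF'|F)+\delta\ \le\ \ell|G|+\delta.\tag{9}$$

**Lemma 7.** *In this setting, let $U=F_{\Omega\setminus G}=F'_{\Omega\setminus G}$. Let $s''$ be any pattern of deficit at most $\delta$. Then the deficit of $s''_G$ under the law of $(A_G,B_G)$ given $U$ has mean at most $8\delta$.*

*Proof.* Write $F''=F^{s''}$ and $J=\{i\notin G:s''_i\ne s_i\}$. Outside $G\cup J$, the vector $F''$ is determined by $U$. By (6),

$$H(F''|U)\le H(LF''_G|U)+\ell|J|+\delta\le\ell|G|+\ell|J|+\delta.\tag{10}$$

The pair $(U,F''_G)$ is a function of $(F,B_G)$. Given $F$, the vectors $F''_J$ and $B_J$ determine each other. Hence (6) and (9) give

$$H(F''|U,F''_G)\ge H(B_J|F,B_G)=H(B_{J\cup G}|F)-H(B_G|F)\ge\ell|J|-2\delta.$$

Subtracting this from the first inequality of (10) yields

$$H(F''_G|LF''_G,U)\le3\delta.\tag{11}$$

Next, (9) gives $H(F|U)\ge H(F|F')\ge\ell|G|-\delta$. Applied to $s,s''$ in both orders, it also gives

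$$H(F)-H(F'')=H(F|F'')-H(F''|F)\le2\delta.$$

Since $U$ is a function of $F$, these bounds and (10) imply

$$H(U|F'')=H(F''|U)-H(F|U)+H(F)-H(F'')\le\ell|J|+4\delta.$$

Finally, $B_J$ is a function of $(U,F'')$. Therefore

$$\begin{aligned}H(LB_G|LF''_G,U)&\ge H(LB_{G\cup J}|F'',U)\\&\ge H(LB_{G\cup J}|F'')-H(U|F'')\ge\ell|G|-5\delta.\end{aligned}$$

Together with (11) and (5), this proves the lemma. ∎

Apply Lemma 7 successively to the $\binom m2$ pairs of patterns, each time within every conditional law obtained so far. Each application multiplies the mean of the sum of the $m$ deficits by at most $8m$. No coordinate of $\mathcal I$ is removed.

It therefore suffices to prove Proposition 6 when **$(s^1_i,\dots,s^m_i)$ is a permutation of $[m]$ for every $i\in\Omega$**. Assume this from now on, and put $n=|\Omega|$.

### Step 2. Additive structure

Let $M_j$ be the operator on $E^\Omega$ that acts as $N_{s^j_i}$ in coordinate $i$. Write $F_j=A+M_jB$; in this step subscripts on $F$ index patterns. The $M_j$ commute, and their pairwise differences are invertible. By (6) and (9),

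$$|H(F_j)-\ell n|\le\delta,\qquad |H(B|F_1)-\ell n|\le\delta,\qquad H(B|F_1)=H(F_2|F_1).\tag{12}$$

For $j\ge3$ define the invertible operators

$$\Phi_j=(M_j-M_1)(M_2-M_j)^{-1},\qquad\chi_j=\Phi_3^{-1}\Phi_j=\chi(M_1,M_2,M_3,M_j).$$

Direct expansion gives

$$F_1+\Phi_jF_2=(M_2-M_j)^{-1}(M_2-M_1)F_j.\tag{13}$$

We use a conditionally independent copy, as in the entropic Balog–Szemerédi–Gowers lemma [17]. Let $(A',B')$ be a conditionally independent copy of $(A,B)$ given $F_1$, and put $F'_j=A'+M_jB'$. Then $F'_1=F_1$. Set

$$\Psi_j=\Phi_jF_2-\Phi_3F'_2.$$

This is a function of $(F_2,F'_2)$. By (13), it is also a function of $(F_j,F'_3)$. These four variables together determine $F_1$, so their joint entropy is at least

$$H(F_1,F_2,F'_2)=H(F_1)+2H(F_2|F_1)\ge3(\ell n-\delta).$$

Consequently

$$H(\Psi_j)\le I(F_2,F'_2;F_j,F'_3)\le4(\ell n+\delta)-3(\ell n-\delta)=\ell n+7\delta.$$

Since $F_2=F_1+(M_2-M_1)B$, we also have

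$$\Psi_j=(\Phi_j-\Phi_3)F_1+(M_2-M_1)\Phi_3(\chi_jB-B').$$

It follows that $H(\chi_jB-B'|F_1)\le\ell n+7\delta$. By (12), the distance $d[\chi_jB;B]$, computed under the law of $B$ given $F_1$, has mean at most $8\delta$.

For each such conditional law define

$$\eta=\sum_{j=3}^md[\chi_jB;B]+\big(\ell n-H(LB)\big)+\big(H(B)-H(LB)\big).\tag{14}$$

Every term is nonnegative. By (6) and (12), the last two have means at most $\delta$ and $2\delta$. So $\eta$ has mean $O(\delta)$.

We now fix one conditional law of $B$. It suffices to prove (8) for this law, with $\eta$ in place of $\delta$.

### Step 3. An almost invariant subspace

Since $\chi_3$ is the identity, $d[B;B]\le\eta$. The polynomial Freiman–Ruzsa theorem gives a subspace $V\subseteq E^\Omega$ with $d[B;U_V]=O(\eta)$.

For every linear map $\psi$ on $E^\Omega$,

$$\big|H(\psi B)-\dim(\psi V)\log p\big|\le2d[B;U_V]=O(\eta).\tag{15}$$

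To see this, take $U_V$ independent of $B$. Then

$$2d[B;U_V]=I(B;B-U_V)+I(U_V;B-U_V).$$

By data processing, the first term is at least $H(\psi B-\psi U_V)-H(\psi U_V)$, which is at least $H(\psi B)-H(\psi U_V)$. The second term bounds the opposite difference in the same way.

Applying (15) to $L$ and to the identity, and using (14), we get

$$\operatorname{codim}LV=O(\eta),\qquad\dim(V\cap\ker L)=O(\eta).\tag{16}$$

For an operator $R$, put $\iota(R)=\dim(V+RV)-\dim V$. Since $\chi_j$ is invertible, the triangle inequality gives

$$\iota(\chi_j)\log p=d[\chi_jU_V;U_V]\le2d[B;U_V]+d[\chi_jB;B]=O(\eta).$$

Both $\iota(R+R')$ and $\iota(RR')$ are at most $\iota(R)+\iota(R')$, and $\iota$ vanishes on scalars. Hence

$$\iota\big(f(\chi_4,\dots,\chi_m)\big)=O_f(\eta)\quad\text{for every fixed polynomial }f.\tag{17}$$

### Step 4. Isolating the coordinates in $\mathcal I$

Let $\rho_j=\chi(\lambda_1,\lambda_2,\lambda_3,\lambda_j)$, and define

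$$P=\prod_{j=4}^m\Big(1-(\chi_j-\rho_j)^{p(p-1)}\Big).$$

We have $(\lambda+T_Q)^p=\lambda$. So $(\lambda+T_Q)^{p(p-1)}$ is $0$ if $\lambda=0$ and is $1$ otherwise. In a coordinate where $s^j_i=\pi(j)$ for all $j$, the scalar part of $\chi_j$ is $\chi(\lambda_{\pi(1)},\lambda_{\pi(2)},\lambda_{\pi(3)},\lambda_{\pi(j)})$. By Lemma 4, $P$ is therefore exactly the coordinate projection onto $E^{\mathcal I}$.

In a coordinate of $\mathcal I$, and for $j\ge4$, the operator $\chi_j$ acts as

$$\chi(\lambda_1,\lambda_2,\lambda_3,\lambda_j+T_j)=\rho_j+\frac{(\lambda_2-\lambda_1)(\lambda_2-\lambda_3)}{(\lambda_2-\lambda_j)^2(\lambda_3-\lambda_1)}\,T_j.$$

The coefficient of $T_j$ is nonzero, so $T_jP$ is a scalar multiple of $(\chi_j-\rho_j)P$. By (17), both $\iota(P)$ and $\iota(T_jP)$ are $O(\eta)$. With (16), this gives three properties of $PV\subseteq E^{\mathcal I}$.

- The space $L(PV)$ has codimension $O(\eta)$ in $(\mathbb F^r)^{\mathcal I}$, since it is the projection of $LV$.
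- We have $\dim(PV\cap\ker L)=O(\eta)$, since $PV\cap V$ has codimension $\iota(P)$ in $PV$.
- We have $\dim(PV+T_jPV)-\dim PV=O(\eta)$, since $PV+T_jPV=P(V+T_jPV)$.

Choose a complement $\Gamma'$ of $PV\cap\ker L$ in $PV$. Extend it by $O(\eta)$ dimensions to a subspace $\Gamma\subseteq E^{\mathcal I}$ on which $L$ is a bijection onto $(\mathbb F^r)^{\mathcal I}$. Then $\Gamma'$ has codimension $O(\eta)$ in both $\Gamma$ and $PV$. Hence

$$\text{the map }\Gamma\to E^{\mathcal I}/\Gamma\text{ induced by }T_j\text{ has rank }O(\eta).\tag{18}$$

### Step 5. Reading off the matrices

Let $k=|\mathcal I|$. On $\Gamma$, the vectors $\alpha_0,\beta_1,\dots,\beta_v\in\mathbb F^{\mathcal I}$ are free and determine the others linearly. So there are $k\times k$ matrices $x_\nu$ and $x'_\mu$, with $x_0=x'_0=1$, such that:

- elements of $\Gamma$ with $\beta_1=\dots=\beta_v=0$ satisfy $\alpha_\nu=x_\nu\alpha_0$ for all $\nu$;
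- elements of $\Gamma$ with $\alpha_0=0$ satisfy $\sum_{\mu=0}^vx'_\mu\beta_\mu=0$.

Let $Q$ be one of the listed matrices. Apply $T_Q$ to the element of the first kind with parameter $\alpha_0$. The image has zero $\alpha$-part, and its $\beta_\mu$-part is $\sum_\nu Q_{\mu\nu}x_\nu\alpha_0$. By (18), this image lies in $\Gamma$ for all $\alpha_0$ in a subspace of codimension $O(\eta)$. It is then an element of the second kind. Therefore

$$\operatorname{rank}\sum_{\mu,\nu}Q_{\mu\nu}x'_\mu x_\nu=O(\eta).$$

The matrices $Q$ of type 2 give $\operatorname{rank}(x'_\mu-x_\mu)=O(\eta)$. Those of type 1 then give $\operatorname{err}(\mathbf x)=O(\eta)$. By hypothesis (4),

$$\sum_\nu\theta_\nu\operatorname{rank}x_\nu\ge\gamma|\mathcal I|-O(\eta).\tag{19}$$

It remains to compare ranks with costs. Fix $\nu\in[v]$, and let $J\subseteq\mathcal I$ index a basis among the rows of $x_\nu$. Let $\psi:E^\Omega\to\mathbb F^J$ read the component $\alpha_\nu$ in the coordinates of $J$. Then $\psi\Gamma=\mathbb F^J$, so $\psi V=\psi PV\supseteq\psi\Gamma'$ has codimension $O(\eta)$. By (15),

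$$\sum_{i\in J}\big(\log p-H(\alpha_\nu(B_i))\big)\le|J|\log p-H(\psi B)=O(\eta).$$

Each summand is a relative entropy with respect to the uniform law on $\mathbb F$. Pinsker's inequality and Cauchy–Schwarz give

$$\sum_{i\in\mathcal I}\Pr[\alpha_\nu(B_i)\ne0]\ge\frac{p-1}p\operatorname{rank}x_\nu-O(\sqrt{n\eta}).$$

Multiply by $\theta_\nu p/(p-1)$, sum over $\nu$, and use (19). This gives (8) with $\eta$ in place of $\delta$, and completes the proof of Proposition 6. ∎

### Proof of Theorem 5(b)

Take any $n$ and any independent $S$ and $(A,B)$ in (7). Put

$$\sigma=\frac{\mathbb E\delta(S)}n,\qquad c_i=\mathbb Ec(B_i),\qquad w_i=\prod_{a=1}^m\big(m\Pr[S_i=a]\big).$$

By the arithmetic–geometric mean inequality, $0\le w_i\le1$.

Draw $s^1,\dots,s^m$ independently from the law of $S$. Then $\Pr[i\in\mathcal I]=m^{-m}w_i$. Apply Proposition 6 with $\delta=\sum_j\delta(s^j)$ and take expectations. Jensen's inequality gives a constant $K$ such that

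$$\sum_iw_i(\gamma-c_i)\le Kn(\sigma+\sqrt\sigma).\tag{20}$$

We also have

$$\log m-H(S_i)\ge\kappa(1-w_i).\tag{21}$$

To prove this, put $u_a=m\Pr[S_i=a]-1$, so that $\sum_au_a=0$. If all $|u_a|\le\frac12$, then $\log(1+u_a)\ge u_a-u_a^2$, and so $1-w_i\le\sum_au_a^2$. Otherwise $1-w_i\le1\le4\sum_au_a^2$. Pinsker's inequality gives $\sum_au_a^2\le2m^2(\log m-H(S_i))$, and (21) follows.

Since $\gamma\le\kappa$ and $c_i\ge0$, inequality (21) implies

$$H(S_i)-c_i\le\log m-\gamma+w_i(\gamma-c_i).$$

Moreover $I(S;\tilde S)\le\sum_iI(S_i;\tilde S_i)=\varepsilon\sum_iH(S_i)$. By (20), the quantity maximized in (7) is therefore at most

$$\varepsilon(\log m-\gamma)+\varepsilon K(\sigma+\sqrt\sigma)-\sigma.$$

For $\varepsilon K\le\frac12$, the last two terms sum to at most $\varepsilon K\sqrt\sigma-\sigma/2\le\varepsilon^2K^2/2$. This bound is uniform in $n$ and in the input laws. ∎

## 4. Infinitely many corners

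### Proof of Theorem 2

Take six variables $x,y,z,f,g,e$ and the system

$$\mathcal Q=\{\,xy-yx,\quad y-xz,\quad fx+gy+e-1\,\}.$$

Then $r=7$, $m=12$, $\kappa=1/1152$ and $C_0=\log(2p^{21})$. Give $x$ weight $\kappa$, give $e$ weight $\kappa t/2$, and give the other variables weight zero. Let $W_{\varepsilon,t}$ be the resulting channel. Its alphabets do not depend on $\varepsilon$ or $t$.

**Solutions.** For an integer $h\ge1$, take a space with basis $[i,j]$, where $i,j\ge0$ and $i+j\le h-1$. Symbols $[i,j]$ outside this triangle denote zero. Define

$$x[i,j]=[i+1,j],\quad z[i,j]=[i,j-1],\quad y[i,j]=[i+1,j-1],\quad f[i,j]=[i-1,j].$$

Let $g[i,j]=[i-1,j+1]$ if $i+j=h-1$, and let $g[i,j]=0$ otherwise. Let $e$ be the coordinate projection onto $[h-1,0]$.

Then $xy=yx$ and $y=xz$. The map $fx$ projects onto the basis vectors with $i+j<h-1$. The map $gy$ projects onto those with $i+j=h-1$ and $j\ge1$. So $fx+gy+e=1$.

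This solution has size $h(h+1)/2$. The matrix $x$ has $h(h-1)/2$ nonzero rows, and $e$ has one. Its normalized cost in Theorem 5(a) is

$$\kappa\,\frac{h(h-1)+t}{h(h+1)}.$$

This is affine in $t$ and equals $\kappa\varphi(t)$ at $t=h-1$ and at $t=h$. It thus equals $\kappa\varphi(t)$ on all of $[h-1,h]$. This proves the lower bound in Theorem 2.

**The rank inequality.** Take arbitrary $k\times k$ matrices $x,y,z,f,g,e$, and write $\operatorname{err}$ for their error. Let $V_i=\ker x\cap\operatorname{im}x^i$, so that

$$\dim V_i=\operatorname{rank}x^i-\operatorname{rank}x^{i+1}.$$

We claim that

$$\dim V_{i+1}\ge\dim V_i-\operatorname{rank}e-O_i(\operatorname{err}).\tag{22}$$

Choose a linear map $\psi:V_i\to\mathbb F^k$ with $x^i\psi u=u$. The polynomial $yx^i-x^{i+1}z$ lies in the ideal generated by $\mathcal Q$. By (3), there is a subspace of $V_i$, of codimension $O_i(\operatorname{err})$, on which

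$$yu=x^{i+1}z\psi u,\qquad xyu=yxu=0,\qquad u=gyu+eu.$$

The first two identities show that $y$ maps this subspace into $V_{i+1}$. The third shows that the kernel of this map lies in $\operatorname{im}e$. This proves (22).

Since $\dim V_0=k-\operatorname{rank}x$, we obtain, for each integer $j\ge0$,

$$k\ge\sum_{i=0}^j\dim V_i\ge(j+1)(k-\operatorname{rank}x)-\frac{j(j+1)}2\operatorname{rank}e-O_j(\operatorname{err}).$$

Rearranging gives

$$\operatorname{rank}x+\frac j2\operatorname{rank}e+O_j(\operatorname{err})\ge\frac j{j+1}\,k.$$

For $t\in[j,j+1]$, take the corresponding convex combination of the inequalities for $j$ and $j+1$, and multiply by $\kappa$. The result is (4) with $\gamma=\kappa\varphi(t)\le\kappa$. Theorem 5(b) gives the matching upper bound. ∎

### Proof of Theorem 1

Entropy on a fixed finite set is definable in $\mathbb R_{\exp}$. Hence so is every set described by a finite-letter formula. A formula for the capacity region gives one for the sum capacity, by taking the supremum of $R_1+R_2$. The map $(\varepsilon,t)\mapsto W_{\varepsilon,t}$ is also definable, because the inverse binary entropy function is.

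Suppose a finite-letter formula were correct on all the channels $W_{\varepsilon,t}$. Limits are first-order expressible, so by Theorem 2 the function

$$\varphi(t)=1152\Big(\log12-\lim_{\varepsilon\downarrow0}\frac{C(W_{\varepsilon,t})-C_0}{\varepsilon}\Big)$$

would be definable. So would the set of $t>0$ at which $\varphi$ is not differentiable.

The slope of $\varphi$ on $[j,j+1]$ is $1/((j+1)(j+2))$. That set is therefore exactly $\{1,2,3,\dots\}$, which contradicts Wilkie's theorem.

For the IFC-CR, regard $W_{\varepsilon,t}$ as a channel whose outputs do not depend on $X_c$. Its capacity region is unchanged. Since $Y_1$ contains $X_2$,

$$I(Y_2;X_2,X_c|X_1)=I(Y_2;X_2|X_1)\le H(X_2|X_1)=I(Y_1;X_2,X_c|X_1).$$

So the whole family satisfies (2), and the same argument applies. ∎

## 5. Proof of Theorem 3

Let $\mathcal T$ be a nonempty finite set of Wang tiles. We encode it by finitely many relations that force infinitely many conjugates to commute, a device in the spirit of Baumslag [18].

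Take variables $e_i,b_i$ for $i\in\mathcal T$, and variables $u_1,u_2,w_1,w_2,z$. Make the last five invertible by adjoining variables and relations for their two-sided inverses. Impose the following relations, for all $i,j\in\mathcal T$ and $a\in\{1,2\}$.

1. The variables $u_1,u_2,w_1,w_2$ commute pairwise, and $z$ commutes with $u_1,u_2$.
2. Each $e_i$ commutes with $w_1,w_2,z$ and $b_j$.
3. $u_ab_ju_a^{-1}=w_ab_jw_a^{-1}$ and $zb_jz^{-1}=b_j+e_j$.
4. $\sum_ie_i=1$, and $e_i\,u_ae_ju_a^{-1}=0$ whenever tile $j$ may not follow tile $i$ in direction $a$.

Introduce new variables for the partial products in each monomial, with their defining equations. This gives a system $\mathcal Q$ of degree at most two. Solutions of the original relations extend to solutions of $\mathcal Q$, and the ideal of $\mathcal Q$ contains the original relations.

Take all weights to be zero. Then $Z=0$, the channels $W_0$ and $W_1$ of Section 2 are deterministic, and $W_\varepsilon=(1-\varepsilon)W_0+\varepsilon W_1$. These channels, and the numbers $m$ and $\kappa$, are computable from $\mathcal T$. Call the limit superior in Theorem 3 the *slope*.

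**If $\mathcal T$ has a doubly periodic tiling, the slope is $\log m$.** In this case some torus $G=(\mathbb Z/N)^2$ has a valid tiling. Let $\Xi$ be the nonempty finite set of pairs $(\xi,\zeta)$, where $\xi:G\to\mathcal T$ is a valid tiling and $\zeta:G\to\mathbb F^{\mathcal T}$ is arbitrary. Define operators on the functions $\Xi\to\mathbb F$ as follows.

- $e_i$ multiplies by $\mathbf 1[\xi(0)=i]$, and $b_j$ multiplies by $\zeta(0)_j$.
- $u_a$ composes with the unit shift of both $\xi$ and $\zeta$ in direction $a$.
- $w_a$ composes with the same shift of $\zeta$ alone.
- $z$ composes with the bijection that fixes $\xi$ and adds $\mathbf 1[\xi(g)=j]$ to $\zeta(g)_j$ for all $g,j$.

Conjugating a multiplication operator by a composition operator composes the multiplier with the underlying bijection. Relations 1–4 follow directly. So $\mathcal Q$ has a solution. Theorem 5(a), together with Theorem 5(b) for $\gamma=0$, shows that the slope is $\log m$.

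**If $\mathcal T$ has no tiling, the slope lies in $[0,\log m-\kappa]$.** Work in the ring presented by the relations. For $g\in\mathbb Z^2$ write $u^g=u_1^{g_1}u_2^{g_2}$, and define $w^g$ similarly. Put $e_j(g)=u^ge_ju^{-g}$ and $b_j(g)=u^gb_ju^{-g}$.

Relations 1 and 3 give $b_j(g)=w^gb_jw^{-g}$. By relation 2, $e_i$ commutes with $b_j(g)$. Conjugating by $z$ shows that $e_i$ also commutes with $b_j(g)+e_j(g)$, and hence with $e_j(g)$. Conjugating by the $u^{g'}$, we find that all the elements $e_j(g)$ commute with one another.

By compactness, some finite square $\Sigma\subset\mathbb Z^2$ has no valid tiling. Expand

$$1=\prod_{g\in\Sigma}\ \sum_{i\in\mathcal T}e_i(g).$$

Every term contains a forbidden adjacent pair, and so vanishes by relation 4. Thus $1$ lies in the ideal of $\mathcal Q$. By (3), hypothesis (4) holds with $\gamma=\kappa$ and some $K_0$. Theorem 5(b) bounds the slope by $\log m-\kappa$. The slope is nonnegative by (7), since $c=0$.

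An algorithm approximating the slope to within $\kappa/4$ would distinguish the two cases. It would halt for every tile set, since (7) and Theorem 5(b) with $\gamma=0$ always place the slope in $[0,\log m]$. This contradicts the theorem of Gurevich and Koryakov. ∎
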